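\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathrm E}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ve}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}

\title{Poisson statistics for directions in non-Pisot self-similar tilings}
\author{Claude}
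\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The directions of the points in a cut-and-project set have limiting statistics which are not Poissonian. Baake, G\"otze, Huck and Jakobi found numerically that the Lan\c con--Billard tiling, whose inflation factor is not a Pisot number, behaves instead like a random point set. We prove this for typical observers in every planar self-similar tiling of finite local complexity whose expansion $\lambda$ has a Galois conjugate, other than $\lambda$ and $\bar\lambda$, outside the unit circle. The points in a long thin random rectangle converge to a Poisson process. Hence the gaps between directions, and the free path lengths in the low-density Lorentz gas, are exponentially distributed. For Pisot expansions a Poisson limit is impossible. The main tool is a structure theorem for stationary line processes without parallel lines.
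\end{abstract}

\maketitle

\section{Introduction}

Let $\cP\subset\R^2$ be a Delone set of constant density $\theta$. For an observer $q\in\R^2$, a unit vector $e$ and $T>0$, put
\begin{equation}\label{PiT}
\Pi_T(\cP;q,e)=\bigl\{(x,y)\in\R^2: q+Tx\,e+T^{-1}y\,e^\perp\in\cP\bigr\}.
\end{equation}
This set records the points of $\cP$ in a rectangle of length $\asymp T$ and width $\asymp T^{-1}$ along the line of sight. Its law for random $e$ determines the fine-scale statistics of the directions in $\cP$, and the free path lengths among small scatterers centred at the points of $\cP$.

Marklof and Str\"ombergsson found the limit as $T\to\infty$ for lattices \cite{MS10} and for regular cut-and-project sets \cite{MS14,MS15}; see \cite{Ham,RSW} for later developments. The limit is a random lattice or a random cut-and-project set, and the proofs use equidistribution on a homogeneous space. The paper \cite{MS15} explained part of the numerical findings of Baake, G\"otze, Huck and Jakobi \cite{BGHJ}. Their experiments also included the Lan\c con--Billard tiling, which is not contained in any cut-and-project set. There the gap distribution was close to the exponential law of independent random points. Numerical data for further substitution tilings can be found in \cite{Sch}. To our knowledge, even the existence of a limit has not been established for any non-Pisot tiling.

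We identify $\R^2$ with $\C$. Call $\cP$ {\em self-similar with expansion} $\lambda$ if it is locally derived from a repetitive self-similar tiling with expansion $z\mapsto\lambda z$ and of finite local complexity under translations (see Section \ref{sec:tilings}). Vertex sets and sets of control points are examples. The number $\lambda$ is an algebraic integer \cite{Ken}. We call its Galois conjugates other than $\lambda$ and $\bar\lambda$ {\em internal}, and we call $\lambda$ {\em Pisot} if all of these have modulus less than one.

\begin{thm}\label{thm:main}
Let $\cP$ be self-similar with expansion $\lambda$. Let $(q,e)$ have any absolutely continuous distribution on $\R^2\times\mathrm S^1$, and let $q_T\in\R^2$ be arbitrary.
\begin{enumerate}
\item[(i)] If $\lambda$ has an internal conjugate of modulus greater than one, then $\Pi_T(\cP;q_T+Tq,e)$ converges in distribution, as $T\to\infty$, to the Poisson process of intensity $\theta$.
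\item[(ii)] If $\lambda$ is Pisot, this convergence fails along every sequence $T\to\infty$.
\end{enumerate}
\end{thm}

The substance of the theorem is part (i). The set $\cP$ is deterministic and has zero entropy, and the only randomness is in the three parameters $(q,e)$. Since $q_T$ is arbitrary, the theorem also holds for every set in the hull of $\cP$. The Lan\c con--Billard tiling \cite{LB,GL} is locally equivalent to a self-similar tiling whose expansion is a power of $1+\mathrm e^{\pi i/5}$; cf.\ \cite[Sec.~6.5]{BG} and \cite{PS}. The conjugate $1+\mathrm e^{3\pi i/5}$ has modulus $1.175\ldots$, so part (i) applies.

We next place the observer at a point of $\cP$. Let $B_T$ be the open disc of radius $T$ about the origin, and $\cP_T=\cP\cap B_T$. For $p\in\cP$ let $N_T(\sigma,e,p)$ be the number of nonzero points of $(\cP-p)\cap B_T$ whose direction lies in the arc of length $2\sigma/(\theta T^2)$ centred at $e$.

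\begin{thm}\label{thm:dir}
Let $\cP$ be as in Theorem \ref{thm:main}(i), and let $\nu$ be an absolutely continuous probability measure on $\mathrm S^1$. For all $\sigma>0$ and integers $r\ge0$,
\[
\lim_{T\to\infty}\frac1{\#\cP_T}\sum_{p\in\cP_T}\Bigl|\nu\{e:N_T(\sigma,e,p)=r\}-\frac{\sigma^r}{r!}\,\mathrm e^{-\sigma}\Bigr|=0 .
\]
\end{thm}

List the directions of the nonzero points of $(\cP-p)\cap B_T$ with multiplicity, and let $F_{T,p}(s)$ be the proportion of gaps which are at least $s$ times the mean gap.

\begin{cor}\label{cor}
Let $\cP$ and $(q,e)$ be as in Theorem \ref{thm:main}(i).
\begin{enumerate}
\item[(i)] We have
\[
\lim_{T\to\infty}\frac1{\#\cP_T}\sum_{p\in\cP_T}\sup_{s\ge0}\bigl|F_{T,p}(s)-\mathrm e^{-s}\bigr|=0 .
\]
\item[(ii)] Place a disc of radius $\rho$ at each point of $\cP$, and let $\ell_\rho$ be the free path length from $\rho^{-1}q$ in direction $e$. For $\xi>0$, the probability that $\rho\ell_\rho>\xi$ tends to $\mathrm e^{-2\theta\xi}$ as $\rho\to0$.
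\end{enumerate}
\end{cor}

Part (ii) is the free path law of the Lorentz gas with Poisson distributed scatterers \cite{BBS}. Two questions remain open. We do not treat the borderline (Salem) case, where the largest internal conjugate has modulus exactly one. We also say nothing about an individual observer, such as a centre of symmetry.

Our main tool does not involve tilings. Every limit of \eqref{PiT} in Theorem \ref{thm:main} is invariant under the maps
\begin{equation}\label{shear}
\tau_u(x,y)=(x,y-a-bx),\qquad u=(a,b)\in\R^2 .
\end{equation}
If we associate with $(x,y)$ the line $\{(a,b):a+bx=y\}$, such a limit becomes a stationary line process. We call $x$ the {\em slope}. Davidson \cite{Dav} conjectured that a stationary line process with second moments and without parallel lines is a mixture of Poisson processes. Papangelou \cite{Pap} proved this under a regularity assumption on conditional intensities, and Kallenberg \cite{Kal} disproved it in general, using a random lattice. We show that every counterexample shares a feature of the lattice: a positive proportion of the lines meeting a disc of radius $S$ can be located with $O(\log S)$ bits of information.

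\begin{thm}\label{thm:structure}
Let $I$ be a compact interval, and let $\Pi$ be a simple point process on $I\times\R$ which is invariant under \eqref{shear}. Assume that almost surely no two points have the same slope, and that almost every ergodic component has intensity measure $\theta\vol$. If $\Pi$ is not a Poisson process, then there are $C,\eta>0$ with the following property. For each large $S$ there is a deterministic family of at most $S^C$ Borel subsets of $I\times[-S,S]$, each of area at most $C$, such that with probability at least $\eta$ one of these sets contains at least $\eta S$ points of $\Pi$.
\end{thm}

A dichotomy in a similar spirit is conjectured by Fr\k aczyk and Machado \cite{FM} for processes invariant under the full special affine group. Our proof uses a form of slow entropy \cite{KT}, and follows the slow divergence of nearby orbits, an idea familiar from Ratner's work \cite{Rat}. The compactness step is analogous to the rigidity of point sets with many collinear triples \cite{DGOS}.

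The link with tilings is as follows. By Theorem \ref{thm:structure}, a bounded number of points of a non-Poisson limit would confine a positive proportion of the other points to a small set. But in the non-Pisot case there are infinitely many translations, each of which maps a fixed proportion of $\cP$ back into $\cP$, and another fixed proportion to new positions. The small set would have to accommodate all of these new positions.

Section \ref{sec:tilings} constructs the translations, and Section \ref{sec:limit} collects the basic properties of the limit processes. Sections \ref{sec:fields}--\ref{sec:structure} prove Theorem \ref{thm:structure}. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorem \ref{thm:dir} and Corollary \ref{cor} in Section \ref{sec:dir}.

\section{Self-similar tilings}\label{sec:tilings}

We follow \cite{Sol}. Tiles are compact, possibly labelled, and equal to the closures of their interiors. A tiling $\cT$ has {\em finite local complexity} if it has finitely many patches of any given diameter up to translation. It is {\em repetitive} if the translates of each patch occur relatively densely. It is {\em self-similar} with expansion $\lambda$, $|\lambda|>1$, if $\lambda D$ is a union of tiles for each $D\in\cT$, and tiles which are translates of each other are subdivided in the same way. We assume all three properties.

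A set $\cA$ is {\em locally derived} from $\cT$ if there is $r_0$ such that the tiles of $\cT-z$ meeting $B_{r_0}$ determine whether $z\in\cA$. The uniformly discrete sets locally derived from $\cT$ are closed under translations, finite unions and finite intersections. Since $\cT$ has uniform patch frequencies \cite[Sec.~3]{Sol}, each such set has a {\em uniform density} $\theta(\cA)$: for bounded Jordan measurable $D$,
\[
T^{-2}\,\#\bigl(\cA\cap(z+TD)\bigr)\to\theta(\cA)\vol(D)\qquad\text{uniformly in }z .
\]

\begin{prop}\label{prop:shifts}
Let $\cP$ be locally derived from $\cT$ and as in Theorem \ref{thm:main}(i). There are $a,b>0$, sets $\cQ_j,\cR_j\subset\cP$ and vectors $v_j$, $j\geq1$, such that
\begin{enumerate}
\item[(i)] $\cQ_j-v_j\subset\cP$;
\item[(ii)] the sets $\cR_j-v_j$ are pairwise disjoint;
\item[(iii)] as $k>j\to\infty$,
\[
\theta(\cQ_j)\to a\theta,\quad\theta(\cR_j)\to b\theta,\quad
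\theta(\cQ_j\cap\cQ_k)\to a^2\theta,\quad\theta(\cR_j\cap\cR_k)\to b^2\theta;
\]
\item[(iv)] each of these sets is locally derived from $\lambda^n\cT$ for all large $n$.
\end{enumerate}
\end{prop}

Property (i) is the partial rigidity that prevents substitution systems from being mixing \cite{DK,Sol}. The hypothesis on $\lambda$ is needed for (ii).

\begin{proof}
Let $\lambda'$ be an internal conjugate with $|\lambda'|>1$. Call $v$ a {\em return vector} if $D,D-v\in\cT$ for some tile $D$. The return vectors are relatively dense and closed under multiplication by $\lambda$. Fix a return vector $v_0\ne0$. Compose a $\Q(\lambda)$-linear map $\C\to\Q(\lambda)$ taking $v_0$ to $1$ with the embedding $\lambda\mapsto\lambda'$. This gives an additive map $z\mapsto z^*$ with $(\lambda z)^*=\lambda'z^*$ and $v_0^*=1$.

Mark a point in each tile, consistently under translations. Let $c(z)$ be the marked point of a tile containing $z$, and put $\beta(z)=c(z)^*$. Each of the differences $c(z)-c(z')$ for $|z-z'|\le1$, $c(\lambda z)-\lambda c(z)$, and $p-c(p)$ for $p\in\cP$, takes finitely many values. So $\beta$ has uniformly bounded oscillation on unit discs. Summing a geometric series, we also find $C_0>0$ with
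\begin{equation}\label{beta}
|\beta(\lambda^nz)-\lambda'^n\beta(z)|\le C_0|\lambda'|^n,\qquad |p^*-\beta(p)|\le C_0\quad(p\in\cP).
\end{equation}

We claim that there are a return vector $v$ and a point $z_0$, with $z_0$ and $z_0-v$ interior to tiles, such that
\[
\zeta:=\beta(z_0)-\beta(z_0-v)-v^*\quad\text{satisfies}\quad|\zeta|>3C_0 .
\]
Suppose not. Then $\beta(z+z')-\beta(z)-\beta(z')$ is bounded, so $\beta$ is within bounded distance of the real-linear map $L(z)=\lim 2^{-n}\beta(2^nz)$. By \eqref{beta}, $L(\lambda z)=\lambda'L(z)$. As $\lambda'\notin\{\lambda,\bar\lambda\}$, this forces $L=0$. Thus $\beta$ is bounded, and so is $v^*$ on the return vectors. This contradicts $(\lambda^nv_0)^*=\lambda'^n$.

Choose $D\in\cT$ with $D-v\in\cT$, and a closed disc $D_0$ in the interior of $D$. Choose a closed disc $D_1$ about $z_0$ such that $D_1$ and $D_1-v$ are interior to tiles. Take a patch containing these four tiles, and let $\mathcal W$ be the set of translations carrying it into $\cT$. Put $a=\theta(\mathcal W)\vol(D_0)$ and $b=\theta(\mathcal W)\vol(D_1)$. For a rapidly increasing sequence $n_j$ define
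\[
v_j=\lambda^{n_j}v,\qquad \cQ_j=\cP\cap\lambda^{n_j}(\mathcal W+D_0),\qquad\cR_j=\cP\cap\lambda^{n_j}(\mathcal W+D_1).
\]
Property (iv) is clear. For $w\in\mathcal W$ the sets $\lambda^n(D+w)$ and $\lambda^n(D+w-v)$ are subdivided identically, which gives (i) if $n_1$ is large. For $z\in\cR_j-v_j$, \eqref{beta} yields
\[
|z^*-\beta(z)-\lambda'^{n_j}\zeta|\le2C_0|\lambda'|^{n_j}+C_0 .
\]
So $|z^*-\beta(z)|\asymp|\lambda'|^{n_j}$, which gives (ii). Finally, for fixed $\cA$ among $\cP,\cQ_j,\cR_j$, uniform density shows that $\theta(\cA\cap\lambda^n(\mathcal W+D_0))\to a\theta(\cA)$ as $n\to\infty$, and likewise for $D_1$ and $b$. This gives (iii).
\end{proof}

\section{The limiting point processes}\label{sec:limit}

By approximation in $L^1$, it suffices to prove Theorem \ref{thm:main}(i) when $(q,e)$ has a continuous density $\psi$ of compact support. Let $\mathcal S$ be the countable family generated from $\cP,\cQ_j,\cR_j$ by the translations $\pm v_j$, finite unions and finite intersections. For $\cA\in\mathcal S$ write $\Pi_T(\cA)=\Pi_T(\cA;q_T+Tq,e)$.

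\begin{lem}\label{lem:limit}
Every sequence $T\to\infty$ has a subsequence along which $(\Pi_T(\cA))_{\cA\in\mathcal S}$ converges jointly in distribution. The limit $(\Pi(\cA))_{\cA\in\mathcal S}$ has the following properties.
\begin{enumerate}
\item[(i)] Its law is invariant under the maps $\tau_u$, and under replacing every $\cA$ by $\cA-v_j$.
\item[(ii)] Each $\Pi(\cA)$ is simple, and no two of its points have the same slope. The map $\cA\mapsto\Pi(\cA)$ preserves finite unions and intersections.
\item[(iii)] For a bounded Borel set $Z$, the count $\#(\Pi(\cA)\cap Z)$ has mean $\theta(\cA)\vol(Z)$ and variance at most $\theta(\cA)\vol(Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z_p=(x,y)$ be the coordinates of $p$ in \eqref{PiT}, let $\bar p=(p-q_T)/T$, and let $\varphi\in C_c(\R^2)$. Only bounded $\bar p$ contribute below. Since $q_T+Tq\mapsto z_p$ preserves area,
\[
T^2\,\E\varphi(z_p)=\int\psi(\bar p-xe,e)\varphi(x,y)\,dx\,dy\,de+o(1).
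\]
Hence $\E\sum_{p\in\cA}\varphi(z_p)\to\theta(\cA)\int\varphi$, which also gives tightness.

For $p\ne p'$ put $k_T(p,p')=\E\varphi(z_p)\varphi(z_{p'})$. The direction $e$ must be within $O(1/(T|p-p'|))$ of one of the vectors $e_\pm=\pm(p'-p)/|p'-p|$. With $d=|\bar p-\bar p'|$ this gives $T^4|k_T|\le C/d$. Therefore the pairs with $d\le\delta$ contribute $O(\delta)$ in total, and (ii) follows. For $d\ge\delta$ we change variables from $(q,e)$ to $(x,y,y')$, with Jacobian $T^4|x-x'|$. We get, uniformly,
\[
T^4k_T(p,p')=\frac1d\sum_\pm\int\psi(\bar p-xe_\pm,e_\pm)\varphi(x,y)\varphi(x\pm d,y')\,dx\,dy\,dy'+o(1).
\]
The main term is continuous in $(\bar p,\bar p')$. By uniform density,
\[
\sum_{p\ne p'\in\cA}k_T(p,p')=\theta(\cA)^2\iint k_T(p,p')\,dp\,dp'+o(1)=\Bigl(\theta(\cA)\int\varphi\Bigr)^2+o(1).
\]
So the variance of $\sum_p\varphi(z_p)$ tends to $\theta(\cA)\int\varphi^2$. Fatou's lemma and approximation give (iii).

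Moving the observer by $ae^\perp/T$ and rotating $e$ by $b/T^2$ acts on \eqref{PiT} as $\tau_{(a,b)}$, up to an error which is $o(1)$ on compact sets. Replacing $\cA$ by $\cA-v_j$ amounts to moving the observer by $v_j$. Both operations change the law of $(q,e)$ by $o(1)$ in total variation. This proves (i).
\end{proof}

\section{Line fields}\label{sec:fields}

Let $\tau$ be a continuous action of $\R^2$ on a Polish space $X$, preserving a probability measure $\mu$. In the application, $\mu$ is the law of $\Pi$. We cannot assume ergodicity, because the family in Theorem \ref{thm:structure} must not depend on the ergodic component. {\em In Sections \ref{sec:fields}--\ref{sec:tame}, the symbols $\E$ and $\Var$ and all integrals and norms refer to ergodic components, unless $\mu$ is named.} Their values are thus invariant functions on $X$.

A {\em slope set} is a Borel set $\fL\subset X\times I$ whose fibres $\fL(\omega)$ are countable, satisfy $\fL(\tau_u\omega)=\fL(\omega)$, and in almost every component contain each fixed $x$ with probability zero. It carries the measure $\fm$ given by
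\[
\int p\,d\fm=\E\,\Sigma p,\qquad\Sigma p(\omega):=\sum_xp(\omega,x).
\]
Put $e_x=(-x,1)$, the direction of the lines $a+bx=y$. By stationarity and Fubini's theorem, the flow $(\omega,x)\mapsto(\tau_{te_x}\omega,x)$ preserves $\fm$. A {\em line field} is a Borel function $p$ on a slope set, extended by zero, which is invariant under this flow. Thus
\begin{equation}\label{profile}
p(\tau_{(a,b)}\omega,x)=p(\tau_{(a+bx,0)}\omega,x).
\end{equation}
We call $y\mapsto p(\tau_{(y,0)}\omega,x)$ the {\em profile} of $x$. The norms $\|p\|_1$, $\|p\|_2$, $\|p\|_\infty$ refer to $\fm$. For integrable $p\ge0$, the formula $m_p(J)=\E\sum_{x\in J}p(\omega,x)$ defines a finite measure on $I$ without atoms.

The next lemma is a version of the second-order formula of Davidson \cite{Dav} and Krickeberg \cite{Kri}.

\begin{lem}\label{lem:pair}
For integrable line fields $p,p'\ge0$ and Borel $\varphi\ge0$,
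\[
\E\sum_{x\ne x'}p(\omega,x)p'(\omega,x')\varphi(x,x')=\iint\varphi\,dm_p\,dm_{p'} .
\]
In particular $\Var\Sigma p=\|p\|_2^2$ for every line field $p\in L^1\cap L^2$.
\end{lem}

\begin{proof}
We may assume that $\varphi=1$ and that $p,p'$ live over disjoint closed intervals of slopes. Consider the measure
\[
M_S(dx,dy)=\sum_{x_0}\delta_{x_0}(dx)\,p(\tau_{(Sy,0)}\omega,x_0)\,dy .
\]
By Birkhoff's theorem it converges almost surely to a measure $m_\omega\otimes dy$ as $S\to\infty$. Since $\tau_u$ shifts each profile by a bounded amount, $m_\omega$ is invariant under all $\tau_u$, and so equals $m_p$. The same holds for $p'$. Let $w\in C_c(\R^2)$ be a probability density. Changing variables from $u=(a,b)$ to $(a+bx,a+bx')$ gives
\[
\frac1{S^2}\int w(u/S)\,\Sigma p(\tau_u\omega)\,\Sigma p'(\tau_u\omega)\,du
=\iint\frac{w(u(z,z'))}{|x-x'|}\,M_S(dz)M'_S(dz'),
\]
where $u(z,z')$ is the point at which the lines $z=(x,y)$ and $z'=(x',y')$ cross. The left side tends to $\E(\Sigma p\,\Sigma p')$ and the right side to $m_p(I)m_{p'}(I)$.
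\end{proof}

By the lemma, the square integrable line fields embed isometrically in the separable space $L^2(\mu)$. So, up to null sets, they all live on one slope set $\fL$, namely the set of slopes at which some member of a dense sequence has a nontrivial profile. This set is a countable union of flow-invariant sets of finite measure. Let $A$ be conditional expectation on $(\fL,\fm)$ with respect to the flow-invariant sets. In other words, $A$ averages along lines. For $Y\in L^2(\mu)$ and $p\in L^1\cap L^2$, Lemma \ref{lem:pair} and duality give
\begin{equation}\label{Aprop}
A\Bigl(\sum_{x'\ne x}p(\omega,x')\Bigr)=\int p\,d\fm,\quad
A(\Sigma p-\E\Sigma p)=p,\quad
\|A(Y-\E Y)\|_2^2\le\Var Y .
\end{equation}
The first identity needs only $p\in L^1$.

\begin{lem}\label{lem:natural}
Let $Y\in L^2(\mu)$. For almost every component and every ergodic extension of it, the field $A(Y-\E Y)$ computed in the extension is the pull-back of the field computed on $X$.
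\end{lem}

\begin{proof}
On the pull-back of $\fL$ this follows from the ergodic theorem for the flow. Let $p\ge0$ be a bounded integrable line field on the extension which vanishes on the pull-back of $\fL$. We must show that $\Sigma p$ is uncorrelated with $Y$.

Let $M_1$ be the measure associated with $p$ in the last proof, and let $\overline M$ be its conditional expectation given $\omega\in X$. Then $\overline M$ is equivariant. Its restriction to the lines $\{x\}\times\R$ of positive mass has bounded density in $y$. These densities are the profiles of an integrable line field on the component which vanishes on $\fL$. If this field could be nonzero for a set of components of positive measure, we could select the joint law of $(\omega,M_1)$ measurably, by von Neumann's selection theorem, and contradict the choice of $\fL$.

So $\overline M$ charges no line $\{x\}\times\R$. Two copies $p_1,p_2$ of $p$, conditionally independent given $\omega$, therefore satisfy $\int p_1p_2\,d\fm=0$. Every ergodic component of the relative product has the given extension as both marginals. By Lemma \ref{lem:pair}, $\Sigma p_1$ and $\Sigma p_2$ are uncorrelated. Hence the conditional expectation of $\Sigma p$ given $\omega$ is constant.
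\end{proof}

Call a line field {\em finite} if it is nonnegative, bounded, and supported on a set of finite measure. By Lemma \ref{lem:pair}, the number of slopes in its support has a finite second moment. A finite field is {\em regular} if its profiles are uniformly Lipschitz, and the number of profiles which are nonzero somewhere in $[-1,1]$ has finite mean. Given a finite field $p$, convolve its profiles with a tent kernel of width $\delta$, subtract $\delta$, and take the positive part. The result is regular, is bounded by $\|p\|_\infty$, and tends to $p$ in $L^1$ and $L^2$ as $\delta\to0$.

\section{Comparing realizations on a large disc}\label{sec:compare}

We write $\langle\cdot\rangle_S$ for the average over $u\in B_S$. Suppose we are given countably many Borel maps from $X$ to Polish spaces, functions on $X$ with finite means, and almost everywhere convergent sequences of invariant functions. By the ergodic theorem and the theorems of Lusin and Egorov, there are a Borel set $X'$ of $\mu$-measure arbitrarily close to one, and a compact set $\fK$ of ergodic components avoiding any prescribed null set, with the following properties.
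\begin{itemize}
\item The given sequences converge uniformly on $\fK$. The means of the given functions are bounded on $\fK$, and their disc averages converge uniformly on $X'$.
\item Let $\omega_n\in X'$ and $S_n\to\infty$. Along a subsequence, the law of $\tau_u\omega_n$, for $u$ uniform in $B_{S_n}$ or in $B_{2S_n}$, converges to an element of $\fK$.
\item The given functions are uniformly integrable for these laws. Each given map is continuous on closed sets which carry all but an arbitrarily small part of their mass, and may therefore be treated as continuous when passing to the limit.
\end{itemize}
We call $X'$ a {\em good set}. The lists are understood to contain the countably many objects built below from the fields in use and from a sequence of regular approximations to them. Examples are the finite set $\{(x,p(\omega,x)):p(\omega,x)\ne0\}$ and the square of its cardinality.

Given $\omega_n^0,\omega_n^1,\omega_n^2\in X'$ and $S_n\to\infty$, a subsequence of the laws of
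\[
(u/S_n,\tau_u\omega_n^0,\tau_u\omega_n^1,\tau_u\omega_n^2),\qquad u\text{ uniform in }B_{S_n},
\]
converges. We call the limit a {\em limit joining}. It is invariant under the diagonal action on $X^3$. Since the elements of $\fK$ are ergodic, almost all its ergodic components have the same three marginals on $X$. On each component the first coordinate $\bar u\in B_1$ is constant. We write $p^i$ for the pull-back of a field $p$ from the $i$th copy of $X$, and $\EE$ for the average over the components of the joining. The index $n$ is usually omitted.

The first lemma says that slopes which agree in the limit mostly differ by $O(1/S)$. A {\em $K$-grid} is a partition of the slope axis into intervals of length $K/S$, called cells.

\begin{lem}\label{lem:cells}
Let $p,p'$ be finite fields and $\gamma>0$. There are an integer $K$, and a $K$-grid depending only on $\omega^0$ and $S$, such that for all sequences as above
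\[
\lim_{\beta\to0}\limsup_{n\to\infty}\Bigl\langle\sum p(\tau_u\omega^0,x)\,p'(\tau_u\omega^1,x')\Bigr\rangle_S\le\gamma .
\]
The sum is over $x,x'$ in different cells with $|x-x'|\le\beta$.
\end{lem}

\begin{proof}
Consider first the pairs with $K_0/S\le|x-x'|\le\beta$. Given $w=(a,b)\in B_R$, substitute $u=u'+te_{x'}$, where $t(x-x')=a+bx$. By \eqref{profile} the summand becomes $p(\tau_{u'+w}\omega^0,x)\,p'(\tau_{u'}\omega^1,x')$. If $K_0\ge CR$, then $u'\in B_{2S}$. Let $n\to\infty$ and then $\beta\to0$. The contribution of these pairs is at most $4\,\EE\int(p\circ\tau_w)^0(p')^1\,d\fm$, for a limit joining over $B_{2S}$.

Now average over $w\in B_R$, and let $p_R$ be the average of $p\circ\tau_w$. We obtain the bound $4\|p_R\|_2\|p'\|_2$. By the ergodic theorem, $\|p_R\|_2^2=\Var\Sigma p_R\to0$ as $R\to\infty$, uniformly on $\fK$. So for suitable $R$ and $K_0$ the contribution is at most $\gamma/2$.

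In the remaining pairs, $x$ is within $K_0/S$ of the end of a cell. The grid can be positioned so that such $x$ carry at most the fraction $2K_0/K$ of $\langle\Sigma p(\tau_u\omega^0)\rangle_S$. The points $u$ at which $\omega^1$ has two slopes within $2K_0/S$ of each other are negligible as $n\to\infty$. So it suffices to take $K$ large.
\end{proof}

The second lemma says that a small discrepancy between two realizations cannot be concentrated on a small part of the disc.

\begin{lem}\label{lem:quartic}
Let $p$ be a finite field and $\eta>0$. There is $C_\eta$ such that in every limit joining the function $r=\|p^0-p^1\|_2$ satisfies
\[
\EE r^4\le\eta\,\EE r^2+C_\eta(\EE r^2)^2 .
\]
\end{lem}

\begin{proof}
On each component let $m$ be the measure on $I$ associated with the field $(p^0-p^1)^2$, so that $r^4=(m\otimes m)(I^2)$. Since this field is bounded and lives on the supports of $p^0$ and $p^1$, short intervals have uniformly small $m$-measure.

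Fix $\delta\in(0,1)$. Call $x$ {\em admissible} if one of the points $\bar u\pm2\delta e_x$ lies in $B_1$. The other slopes lie in an interval of length $O(\delta)$. Let $\mathcal G$ be the set of pairs of admissible slopes with $|x-x'|>\delta$. For small $\delta$, the complement of $\mathcal G$ has $(m\otimes m)$-measure at most $\eta r^2$. It remains to prove
\begin{equation}\label{transv}
\EE\,(m\otimes m)(\mathcal G)\le C\delta^{-3}(\EE r^2)^2
\end{equation}
with $C$ independent of $p$. For this we may assume, by approximation, that $p$ is regular.

Take the grid of Lemma \ref{lem:cells}, with $p'=p$. For a cell $J$ with midpoint $x_J$ put
\begin{gather*}
h(u,J)=\sum_{x\in J}\bigl(p(\tau_u\omega^0,x)-p(\tau_u\omega^1,x)\bigr),\\
H_L(u,J)=\frac1{2L}\int_{-L}^Lh(u+(s,0),J)^2\,ds .
\end{gather*}
Expanding the square and using Lemma \ref{lem:cells}, we get
\begin{equation}\label{celldist}
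\limsup_{n\to\infty}\Bigl\langle\sum_JH_{2K}(u,J)\Bigr\rangle_S\le\EE r^2+2\gamma .
\end{equation}

Call $u$ {\em simple} if, for $i=0,1$, no cell contains two slopes whose profiles for $\tau_u\omega^i$ are nonzero somewhere in $[-3K,3K]$. By regularity, the proportion of simple $u$ tends to one. Let $u$ be simple and put $h_t(s)=h(u+te_{x_J}+(s,0),J)$. For $|t|\le2S$ and $|s|\le2K$, \eqref{profile} gives
\[
h_t(s)=P(s+t\alpha)-P'(s+t\alpha')
\]
with two profiles $P,P'$, possibly zero, and $|\alpha|,|\alpha'|\le K/(2S)$. Hence, for $|t|\le S$ and $|s|\le K$,
\[
h_0(s)=h_t(s-t\alpha)+h_t(s-t\alpha')-h_{2t}(s-t\alpha-t\alpha').
\]
Suppose $x_J$ is admissible for $u/S$. We square this identity, and average over $s$ and over $t$ in $[0,\delta S]$ or $[-\delta S,0]$. With $u=(a,b)$ the result is
\[
H_K(u,J)\le\frac C\delta\,\overline H(a+bx_J,J),\qquad
\overline H(y,J):=\frac1S\int H_{2K}\bigl((y,0)+te_{x_J},J\bigr)\,dt,
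\]
where the integral is over the part of the line inside $B_S$.

For two cells with $|x_J-x_{J'}|>\delta$, use $a+bx_J$ and $a+bx_{J'}$ as coordinates for $u$. Summing over all such pairs of admissible cells, we find
\begin{align*}
\Bigl\langle 1_{u\text{ simple}}\sum_{J,J'}H_K(u,J)H_K(u,J')\Bigr\rangle_S
&\le\frac C{\delta^3S^2}\Bigl(\sum_J\int\overline H(y,J)\,dy\Bigr)^2\\
&=\frac{C\pi^2}{\delta^3}\Bigl\langle\sum_JH_{2K}(u,J)\Bigr\rangle_S^2 .
\end{align*}
The left side is an average over two shifts $s,s'\in[-K,K]$. For each pair of shifts, its lower limit is at least $\EE(m\otimes m)(\mathcal G)$, by Fatou's lemma and Lemma \ref{lem:pair}. Here we use $p\ge0$: placing two slopes with the same limit in different cells can only increase $\sum_Jh^2$. Now \eqref{celldist} gives \eqref{transv} as $\gamma\to0$.
\end{proof}

The third lemma is a compactness statement. Fix finite fields $p,k$, a flow-invariant set $\fE\subset\fL$ of finite measure, and a bounded Borel function $W(\omega,x,x')$. On each component of a limit joining put
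\begin{equation}\label{Bdef}
\mathcal B=\E\sum_{x\ne x'\in\fE(\omega^0)}(p^1-p^2)(x)\,W(\omega^0,x,x')\,(k^1-k^2)(x').
\end{equation}

\begin{lem}\label{lem:compact}
For each $\gamma>0$ there is $C_\gamma$ with the following property. For $\omega^0\in X'$ and large $S$ there is a Borel partition $\mathcal D(\omega^0,S)$ of $X$ into at most $C_\gamma$ sets such that, if $\omega_n^1$ and $\omega_n^2$ lie in the same element of $\mathcal D(\omega_n^0,S_n)$ for all $n$, then $|\EE\mathcal B|\le\gamma$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:pair} we may assume that $p$ and $k$ are regular. Let $\Omega$ be the set of $(u,x)$ with $u\in B_{2S}$ and $x\in\fE(\tau_u\omega^0)$. We give it the product of $du/\vol(B_S)$ and counting measure. Its total mass is bounded. For functions on $\Omega$ put
\[
\mathcal B_S(\varphi,\varphi')=\Bigl\langle\sum_{|x-x'|\ge\beta}\varphi(u,x)\,W(\tau_u\omega^0,x,x')\,\varphi'(u,x')\Bigr\rangle_S .
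\]
The function $(\#\fE(\tau_u\omega^0))^2$ is uniformly integrable. Hence, on uniformly bounded functions, $\mathcal B_S$ is continuous in the $L^1$ norm, uniformly in $\omega^0$ and large $S$.

Apply Lemma \ref{lem:cells} to $1_\fE$ and $p+k$, with a small tolerance. For $\omega\in X$ and $(u,x)\in\Omega$, let $p_\omega(u,x)$ be the sum of $p(\tau_u\omega,x')$ over $x'$ in the cell of $x$, truncated at $\sup p$. Define $k_\omega$ likewise. By Lemmas \ref{lem:cells} and \ref{lem:pair}, if the tolerance and $\beta$ are small, then
\[
\limsup_{n\to\infty}\bigl|\mathcal B_S(p_{\omega^1}-p_{\omega^2},k_{\omega^1}-k_{\omega^2})-\EE\mathcal B\bigr|\le\gamma/3 .
\]

For $u\in B_S$ and small $\delta$ put $V\varphi(u,x)=(\delta S)^{-1}\int_0^{\delta S}\varphi(u+te_x,x)\,dt$. Moving $u$ by $te_x$ shifts the profiles in the cell of $x$ by at most $\delta K$. By regularity, $Vp_{\omega^i}-p_{\omega^i}$ and $Vk_{\omega^i}-k_{\omega^i}$ have $L^1$ norm $O(\delta K)+o(1)$ over $B_S$. So for small $\delta$ we may insert $V$ in both arguments of $\mathcal B_S$, at the cost of another $\gamma/3$.

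The map $(u,t,t')\mapsto(u+te_x,u+t'e_{x'})$ is injective with Jacobian $|x-x'|$. Therefore $\mathcal B_S(V\varphi,V\varphi')=(\varphi,\mathsf K\varphi')_{L^2(\Omega)}$, where $\mathsf K$ is an integral operator whose kernel is bounded by $C/(\beta\delta^2)$. This operator depends only on $\omega^0$ and $S$, and its Hilbert--Schmidt norm is bounded independently of them. So the set $\{\mathsf Kk_\omega:\omega\in X\}$ can be divided into a bounded number of pieces of any prescribed diameter. Their preimages form the required partition.
\end{proof}

\section{Tame functions}\label{sec:tame}

For $Y\in L^2(\mu)$ put
\[
d^Y_S(\omega,\omega')=\bigl\langle|Y(\tau_u\omega)-Y(\tau_u\omega')|^2\bigr\rangle_S^{1/2}.
\]
We call $Y$ {\em tame} if for each $\ve>0$ there are constants $C,S_0$ and a Borel set of $\mu$-measure at least $1-\ve$ with the following property. For every $S\ge S_0$ this set can be divided into at most $S^C$ Borel pieces, each of which has $d^Y_s$-diameter at most $\ve$ for all $s\in[S_0,S]$.

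Truncations of tame functions are tame, and so are bounded invariant functions. Fix a sequence $Y_1,Y_2,\ldots$ of bounded tame functions which is $L^2(\mu)$-dense in the set of all tame functions, and includes enough invariant functions to separate the ergodic components. Let $\fT\subset\fL$ be the union of the supports of the fields $A(Y_l-\E Y_l)$, and put $\fW=\fL\setminus\fT$. By \eqref{Aprop},
\begin{equation}\label{tamezero}
\text{a finite field $g$ on $\fW$ vanishes if $\Sigma g$ is tame.}
\end{equation}

Let $\mathcal C$ be the set of integrable line fields $f$ on $\fW$ with $0\le f\le\frac12$. We show that these satisfy the Poisson formula.

\begin{prop}\label{prop:wild}
For every $f\in\mathcal C$,
\[
\E\prod_x\bigl(1-f(\omega,x)\bigr)=\mathrm e^{-\|f\|_1}.
\]
\end{prop}

\begin{proof}
Suppose not. Then there are a sign $\iota$, constants $\Delta_0,\alpha>0$ and $f_*\in\mathcal C$ such that the functional
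\[
\Delta(f)=\iota\Bigl(\E\prod_x(1-f(\omega,x))-\mathrm e^{-\|f\|_1}\Bigr)
\]
satisfies $\Delta(f_*)-2\alpha\|f_*\|_1\ge2\Delta_0$ on a set of components of positive measure. We work on these components, and extend all fields by zero on the others. We will construct a nonzero field $g$ which violates \eqref{tamezero}. Below, $\ve>0$ is small, and the constants $c,C$ do not depend on it.

\smallskip
{\em Step 1: an almost critical point.} Put
\[
Z[f](\omega,x)=\prod_{x'\ne x}(1-f(\omega,x')),\qquad\Gamma(f)=\iota\bigl(\mathrm e^{-\|f\|_1}-AZ[f]\bigr).
\]
By Lemma \ref{lem:pair}, for $f,f+h\in\mathcal C$,
\begin{equation}\label{Deltaexp}
\Delta(f+h)=\Delta(f)+\int\Gamma(f)h\,d\fm+O(\|h\|_1^2).
\end{equation}
With $Y=\prod_x(1-f)$ we have $Y=(1-f)Z[f]$, and hence
\begin{equation}\label{Gamma}
\Gamma(f)+\Delta(f)=-\iota A(Y-\E Y)-\iota fAZ[f].
\end{equation}

Fix a smooth function $\chi$ which is $0$ on $(-\infty,\alpha]$, strictly increasing on $[\alpha,2\alpha]$, and $\frac12$ on $[2\alpha,\infty)$. Define $U(t)=\int_0^t\chi^{-1}(s)\,ds$ on $[0,\frac12]$. Then $U$ is strongly convex, $\alpha t\le U(t)\le2\alpha t$, and $st-U(t)$ is maximal at $t=\chi(s)$. Consider
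\[
\mathcal J(f)=\Delta(f)-\int U(f)\,d\fm\le1 .
\]
Elements of $\mathcal C$ can be glued along invariant sets. So for any $\ve'>0$ there is $f\in\mathcal C$ with $\mathcal J(f)\ge\mathcal J(f')-\ve'$ almost everywhere, for every $f'\in\mathcal C$. If $\ve'\le\Delta_0$, then $\Delta(f)\ge\Delta_0$ and $\|f\|_1\le1/\alpha$. By \eqref{Gamma} and \eqref{Aprop}, the set
\[
\fE=\fW\cap\{\Gamma(f)>-\Delta_0/2\}
\]
has measure at most $C$. Put $k=1_\fW\,\Gamma(f)_+$, a finite field on $\fE$.

Let $D=\Gamma(f)(\chi(k)-f)-U(\chi(k))+U(f)$. Convexity and \eqref{Deltaexp} give, for $0\le t\le1$,
\[
\ve'\ge\mathcal J\bigl(f+t(\chi(k)-f)\bigr)-\mathcal J(f)\ge t\int D\,d\fm-Ct^2 .
\]
So $\int D\,d\fm\le C\sqrt{\ve'}$. But $D\ge c(\chi(k)-f)^2$ on $\fE$, while on $\fW\setminus\fE$ we have $k=0$ and $D\ge\alpha f$. Choosing $\ve'$ small, we obtain
\begin{equation}\label{almost}
\|\chi(k)-f\|_1\le\ve .
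\end{equation}

\smallskip
{\em Step 2: an exact equation.} For a line field $g\in L^2$ define
\[
\Phi(g)=\iota\bigl(\mathrm e^{-\|f\|_1}-AZ[\chi(g)]\bigr),
\]
with $f$ fixed as in Step 1. Its derivative is
\begin{gather*}
\Phi'_gh=\iota A\Bigl(\sum_{x'\ne x}W_g(x,x')h(x')\Bigr),\\
W_g(x,x')=\chi'(g(x'))\prod_{x''\ne x,x'}\bigl(1-\chi(g(x''))\bigr).
\end{gather*}
Since $\chi\ge0$ has bounded second derivative, $\chi'^2\le C\chi$. Also $\prod(1-\chi)\le\exp(-\sum\chi)$. By the Cauchy--Schwarz inequality, the function $(g_x)\mapsto\prod_x(1-\chi(g_x))$ therefore has bounded first and second derivatives on $\ell^2$. The first identity in \eqref{Aprop} now yields
\begin{equation}\label{smooth}
\begin{gathered}
\|\Phi'_gh\|_\infty\le C\|h\|_2,\qquad
\|(\Phi'_g-\Phi'_{\tilde g})h\|_\infty\le C\|g-\tilde g\|_2\|h\|_2,\\
\|\Phi(g+h)-\Phi(g)-\Phi'_gh\|_\infty\le C\|h\|_2^2 .
\end{gathered}
\end{equation}
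The same identity and \eqref{almost} give $\|\Phi(k)-\Gamma(f)\|_\infty\le\ve$.

Put $\Psi(g)=\Phi(g)+\Phi'_g(k-g)$, and consider the ball $\|g-k\|_2\le2\ve\,\fm(\fE)^{1/2}$. For small $\ve$, \eqref{smooth} shows that on this ball
\begin{equation}\label{Psi}
\|\Psi(g)-\Gamma(f)\|_\infty\le2\ve,\qquad\|\Psi(g)-\Psi(\tilde g)\|_\infty\le C\ve\|g-\tilde g\|_2 .
\end{equation}
In particular $1_\fW\Psi(g)_+$ is supported on $\fE$, and $g\mapsto1_\fW\Psi(g)_+$ is a contraction of the ball into itself. Its fixed point is a finite field on $\fE$ with
\begin{equation}\label{fixed}
g=1_\fW\Psi(g)_+,\qquad\|g-k\|_2\le C\ve .
\end{equation}
It is nonzero. Otherwise \eqref{almost} would give $\|f\|_1\le C\ve$, contrary to $\Delta(f)\ge\Delta_0$.

\smallskip
{\em Step 3: three nearby solutions.} Fix a good set $X'$. Consider a limit joining in which, for every $l$, the three copies of $Y_l$ coincide. Then the three marginals are equal. We work on one ergodic component of the joining, with its own maximal slope set and its own operator $A$.

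By Lemma \ref{lem:natural}, the three pull-backs of $\fT$ coincide. Put $G^i=\Phi(g^i)+\Phi'_{g^i}(k^i-g^i)$. We claim that $g^i=(G^i)_+$ everywhere outside $\fT$. On the $i$th pull-back of $\fL$ this is \eqref{fixed}. At all other slopes, Lemma \ref{lem:natural} and \eqref{Gamma} give $\Gamma(f^i)=-\Delta(f)$. The estimates \eqref{smooth} and \eqref{Psi} hold in any extension, with the same proof. So at these slopes $G^i\le-\Delta_0+2\ve<0$, as required.

Write $r_i=\|g^i-g^0\|_2$ for $i=1,2$. By \eqref{smooth}, $\|G^i-G^0\|_\infty\le C(r_i+\ve)$. Outside $\fT\cup\fE^0$ we have $G^0\le-\Delta_0/2+2\ve$. Hence $g^i$ vanishes outside $\fE^0$ if $r_i\le c$. In all cases, the integral of $(g^i)^2$ outside $\fE^0$ is therefore at most $Cr_i^4$. Again by \eqref{smooth},
\[
\bigl\|G^i-\Phi(g^0)-\Phi'_{g^0}(k^i-g^0)\bigr\|_\infty\le C(r_i^2+\ve r_i).
\]
On $\fE^0$ we have $(g^1-g^2)^2\le(g^1-g^2)(G^1-G^2)$. Integrating this, and using $\fm(\fE^0)\le C$, we obtain
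\begin{equation}\label{three}
\|g^1-g^2\|_2^2\le2\mathcal B+C\sum_{i=1,2}(r_i^4+\ve^2r_i^2),
\end{equation}
where
\[
\mathcal B=\int_{\fE^0}(g^1-g^2)\,\Phi'_{g^0}(k^1-k^2)\,d\fm .
\]
Since $W_g(x,x')=0$ for $x'$ outside $\fE$, this is the expression \eqref{Bdef} with $p=g$ and $W=\iota W_g$.

Suppose that $\EE r_i^2\le r^2$ for $i=1,2$ and that $|\EE\mathcal B|\le r^2/100$. By \eqref{three} and Lemma \ref{lem:quartic},
\[
\EE\|g^1-g^2\|_2^2\le r^2/50+C(\ve^2+\eta+C_\eta r^2)r^2 .
\]
We take $\ve$ so small from the outset that $C\ve^2\le1/50$. Then we choose $\eta$ small. For all sufficiently small $r>0$ it follows that
\begin{equation}\label{contract}
\EE\|g^1-g^2\|_2^2\le r^2/10 .
\end{equation}

\smallskip
{\em Step 4: $\Sigma g$ is tame.} Write $d_s=d_s^{\Sigma g}$. Fix a small $r$, and take the partitions $\mathcal D$ from Lemma \ref{lem:compact} with $\gamma=r^2/100$. We claim that there is an integer $l$ with the following property.
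\begin{quote}
Let $s\ge l$ and $\omega^0,\omega^1,\omega^2\in X'$. Suppose that $d_s(\omega^0,\omega^i)\le r$ and $d_s^{Y_j}(\omega^0,\omega^i)\le1/l$ for $i=1,2$ and $j\le l$, and that $\omega^1,\omega^2$ lie in the same element of $\mathcal D(\omega^0,s)$. Then $d_s(\omega^1,\omega^2)\le r/2$.
\end{quote}
Indeed, counterexamples with $l\to\infty$ would produce a limit joining as in Step 3. By Lemma \ref{lem:pair}, $d_s(\omega^i,\omega^{i'})^2$ would tend to $\EE\|g^i-g^{i'}\|_2^2$, and this contradicts \eqref{contract}.

The disc averages of $(\Sigma g)^2$ converge uniformly on $X'$ to bounded limits. So there is $\delta>0$ such that, for large $s$ and $\omega,\omega'\in X'$,
\begin{equation}\label{enlarge}
d_s(\omega,\omega')\le r/2\quad\Longrightarrow\quad d_{s'}(\omega,\omega')\le r\ \text{ for }s\le s'\le(1+\delta)s .
\end{equation}
Fix a large $S_0$. Recall that $Y_1,\ldots,Y_l$ are tame and that $L^2(B_{S_0})$ is separable. After removing a set of small measure from $X'$, we can therefore divide the rest, for each $S\ge S_0$, into $S^{O(1)}$ pieces with two properties: their $d_{S_0}$-diameter is at most $r$, and their $d_s^{Y_j}$-diameter is at most $1/l$ for $j\le l$ and $S_0\le s\le S$.

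We refine this partition successively at the scales $s=(1+\delta)^nS_0\le S$. In each current piece we choose a point $\omega^0$, and split the piece by $\mathcal D(\omega^0,s)$. By the claim and \eqref{enlarge}, the new pieces have diameter at most $r$ at all scales from $s$ to $(1+\delta)s$. There are $O(\log S)$ steps, and each multiplies the number of pieces by at most $C_\gamma$. So the final partition has $S^{O(1)}$ pieces. As $r$ and $1-\mu(X')$ are arbitrarily small, $\Sigma g$ is tame. This contradicts \eqref{tamezero}.
\end{proof}

\section{Proof of Theorem \ref{thm:structure}}\label{sec:structure}

Let $X$ be the space of locally finite counting measures on $I\times\R$, and let $\mu$ be the law of $\Pi$. The slopes of the points of $\Pi$ form a slope set. A function $\varphi\in C_c(I\times\R)$ with $0\le\varphi\le\frac12$ defines a line field by $f(\Pi,x)=\varphi(x,y)$ for $(x,y)\in\Pi$. If the slope set of $\Pi$ were contained in $\fW$, Proposition \ref{prop:wild} would show that $\Pi$ has the generating functional of the Poisson process.

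So there is a bounded tame function $Y$ such that, for a set of points $z=(x,y)\in\Pi$ of positive intensity, the field $A(Y-\E Y)$ has a nontrivial profile $P_z$ at $x$. By \eqref{Aprop} and stationarity, $P_z\in L^2(\R)$. Choose $w\in C_c^\infty(\R)$ with $\int w=0$ such that $\int w(s)P_z(y+s)\,ds\ne0$ for a set of points of positive intensity. For a function $F$ on $\R^2$ put
\[
\mathsf R_SF(x,y)=\frac1S\int_0^S\!\!\int w(s)F(y+s-tx,t)\,ds\,dt .
\]
Write $Y_\omega(u)=Y(\tau_u\omega)$ and $Z_S=I\times[-S,S]$. From now on, expectations refer to $\mu$. By the ergodic theorem along lines and stationarity in $y$, there are $c,c'>0$ such that for large $S$
\begin{equation}\label{biased}
\E\,\#\{z\in\Pi\cap Z_S:|\mathsf R_SY_\Pi(z)|>2c'\}\ge cS .
\end{equation}

On $Z_S$, the function $\mathsf R_SF$ depends only on the restriction of $F$ to $B_{LS}$, for some fixed $L$. Plancherel's theorem, first in $y$ and then in $x$, gives
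\[
\int_{Z_S}|\mathsf R_SF|^2\le\frac C{S^2}\,\sup_\xi\frac{|\widehat w(\xi)|^2}{|\xi|}\int_{B_{LS}}|F|^2 .
\]
The supremum is finite because $\int w=0$. Hence each of the sets
\[
K(\omega)=\{z\in Z_S:|\mathsf R_SY_\omega(z)|>c'\}
\]
has area at most $C$.

Apply the definition of tameness to $Y$ at scale $LS$, with a small $\ve$, and choose one point $\omega$ in each piece. The corresponding sets $K(\omega)$ form our family. If $\Pi$ lies in the piece of $\omega$, then
\[
\sum_{z\in\Pi\cap Z_S}|\mathsf R_S(Y_\Pi-Y_\omega)(z)|\le\frac CS\int_{B_{LS}}|Y_\Pi-Y_\omega|\,n(u)\,du\le C\ve S\,\langle n^2\rangle_{LS}^{1/2}.
\]
Here $n(u)$ is the number of points of $\tau_u\Pi$ in a fixed bounded set. By Lemma \ref{lem:pair}, $n(u)$ and $\#(\Pi\cap Z_S)/S$ have bounded second moments. So the points in \eqref{biased} which lie outside $K(\omega)$ contribute $O(\ve S)$. The event that $\Pi$ lies in no piece contributes $O(\sqrt\ve\,S)$. For small $\ve$, the expected number of points of $\Pi$ in the set belonging to its own piece is therefore at least $cS/2$. The second moment bound now gives the theorem.\qed

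\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

(i) Take a limit as in Lemma \ref{lem:limit}, and put $\Pi=\Pi(\cP)$. We must show that $\Pi$ is Poisson. Suppose that its restriction to some strip $I\times\R$ is not. Lemma \ref{lem:limit}(iii), applied to rectangles which are long in the $y$-direction, shows that almost every ergodic component has intensity $\theta\vol$. So Theorem \ref{thm:structure} applies. In what follows, constants do not depend on $S$.

Let $n(z_1,\ldots,z_m)$ be the number of sets in the family of Theorem \ref{thm:structure} which contain $z_1,\ldots,z_m$. Put
\[
\Lambda(z_1,\ldots,z_m)=\bigl\{z:n(z_1,\ldots,z_m,z)\ge S^{-1/2}n(z_1,\ldots,z_m)>0\bigr\}.
\]
For fixed $S$ there are finitely many such sets. By Markov's inequality, each has area at most $CS^{1/2}$. For point sets $\Xi,\Xi'$ define
\[
\cN_m(\Xi,\Xi')=S^{-m-1}\sum_{z_1,\ldots,z_m\in\Xi\cap Z_S}\#\bigl(\Xi'\cap\Lambda(z_1,\ldots,z_m)\bigr).
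\]

Fix an integer $m_0>2C$, and suppose that $z_1,\ldots,z_{m_0}$ lie in one set of the family. As $m$ goes from $0$ to $m_0$, the number $n(z_1,\ldots,z_m)$ decreases from at most $S^C$ to at least $1$. So $z_{m+1}\in\Lambda(z_1,\ldots,z_m)$ for some $m<m_0$. Let $G$ be the event $\#(\Pi\cap Z_S)\le2\theta\vol(Z_S)$, whose probability tends to one. By Theorem \ref{thm:structure}, for each large $S$ there is $m<m_0$ with
\begin{equation}\label{predict}
\E\bigl(1_G\,\cN_m(\Pi,\Pi)\bigr)\ge c>0 .
\end{equation}

We now restrict the first $m$ points to $\Pi(\cQ_j)$ and the last point to $\Pi(\cR_j)$. Let $w_j$ be the indicator function of $\Pi(\cQ_j)^m\times\Pi(\cR_j)$, and let $\overline w=J^{-1}\sum_{j\le J}w_j$. Consider
\begin{equation}\label{wvar}
S^{-m-1}\sum_{(\Pi\cap Z_S)^{m+1}}(\overline w-a^mb)^2 .
\end{equation}
On expanding the square, each term factors into $m+1$ normalized counts $S^{-1}\#(\Pi(\cA)\cap Z_S)$. Here $\cA$ is one of the sets $\cP$, $\cQ_j$, $\cR_j$, $\cQ_j\cap\cQ_k$, $\cR_j\cap\cR_k$. These counts are bounded on $G$, and by Lemma \ref{lem:limit}(iii) they are within $O(S^{-1/2})$ of their means in $L^2$. By Proposition \ref{prop:shifts}(iii), the expectation of \eqref{wvar} on $G$ is thus $O(S^{-1/2})+o(1)$ as $J\to\infty$.

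Together with \eqref{predict} and the Cauchy--Schwarz inequality, this gives, for large $S$,
\begin{equation}\label{lower}
\liminf_{J\to\infty}\frac1J\sum_{j\le J}\E\min\bigl(1,\cN_m(\Pi(\cQ_j),\Pi(\cR_j))\bigr)\ge c'>0 .
\end{equation}
The minimum costs only a constant factor, because $\cN_m$ is bounded on $G$.

By Lemma \ref{lem:limit}(i) we may replace $\cQ_j,\cR_j$ in \eqref{lower} by $\cQ_j-v_j,\cR_j-v_j$. Now $\cQ_j-v_j\subset\cP$, and the union $\mathcal U_J=\bigcup_{j\le J}(\cR_j-v_j)$ is disjoint. By monotonicity and concavity, the average in \eqref{lower} is at most
\begin{equation}\label{upper}
\E\min\bigl(1,J^{-1}\cN_m(\Pi,\Pi(\mathcal U_J))\bigr).
\end{equation}
For each of the finitely many sets $\Lambda$, Lemma \ref{lem:limit}(iii) shows that $J^{-1}\#(\Pi(\mathcal U_J)\cap\Lambda)$ tends in $L^2$ to the constant $b\theta\vol(\Lambda)$. So the limit of \eqref{upper} as $J\to\infty$ is at most $CS^{-1/2}$ plus the probability that $G$ fails. For large $S$ this contradicts \eqref{lower}.

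\smallskip
(ii) If $\lambda$ is Pisot, the return vectors of $\cT$ form a Meyer set, by a theorem of Lee and Solomyak \cite{LS}. Finitely many translates of this set cover $\cP$, so $\cP-\cP$ is uniformly discrete. A difference of two points of $\Pi_T$ in $[0,1]\times[-S,S]$ comes from a vector $v\in\cP-\cP$ with $|v|\le2T$ and $|v\cdot e^\perp|\le2S/T$. For uniformly distributed $e$ and large $T$, the expected number of such vectors is at most
\[
1+\sum_{0<|v|\le2T}\frac{CS}{T|v|}=O(S).
\]
By absolute continuity, the probability of finding more than $S^{3/2}$ distinct differences is therefore small for large $S$, uniformly in large $T$. A Poisson process has $\asymp S^2$ distinct differences in the interior of this rectangle with probability tending to one. Distinct differences persist under small perturbations, so the Poisson process cannot be a limit.\qed

\section{Proof of Theorem \ref{thm:dir} and Corollary \ref{cor}}\label{sec:dir}

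We may assume that $\nu$ has a continuous density. Let $\Pi$ be the Poisson process of intensity $\theta$. For continuous $\varphi\ge0$ with compact support in $\{x>0\}$ put
\[
Y(\Xi)=\exp\Bigl(-\sum_{z\in\Xi}\varphi(z)\Bigr),\quad Y_0=\E Y(\Pi),\quad
Y_L(\Xi)=\frac1L\int_0^LY(\tau_{(0,b)}\Xi)\,db .
\]
Rotating $e$ by $b/T^2$ acts on $\Pi_T(\cP;p,e)$ as $\tau_{(0,b)}$, up to $o(1)$ on compact sets. The mean number of its points in a compact set is bounded uniformly in $p$ and $T$. Hence, for fixed $L$,
\begin{multline*}
\frac1{T^2}\sum_{p\in\cP_T}\Bigl|\int Y(\Pi_T(\cP;p,e))\,d\nu(e)-Y_0\Bigr|\\
\le\frac C{T^2}\sum_{p\in\cP_T}\int\bigl|Y_L(\Pi_T(\cP;p,e))-Y_0\bigr|\,de+o(1).
\end{multline*}
Let $(q,e)$ be uniform in $B_3\times\mathrm S^1$, and put $\Pi_T=\Pi_T(\cP;Tq,e)$. If $z\in\Pi_T$ corresponds to $p$, then $\Pi_T-z=\Pi_T(\cP;p,e)$. So the main term on the right is at most
\[
C\,\E\sum_{z\in\Pi_T\cap[0,1]^2}|Y_L(\Pi_T-z)-Y_0| .
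\]
This tends to $C\theta\,\E|Y_L(\Pi)-Y_0|$, by Theorem \ref{thm:main}, the second moment bound in the proof of Lemma \ref{lem:limit}, and Mecke's formula. The variables $Y(\tau_{(0,b)}\Pi)$ are independent for distant values of $b$, so the last expression tends to zero as $L\to\infty$.

Thus, for $p$ uniform in $\cP_T$, the $\nu$-law of $\Pi_T(\cP;p,e)$ on $\{x>0\}$ converges in probability to the Poisson law. In the coordinates \eqref{PiT}, the sector defining $N_T(\sigma,e,p)$ converges to the triangle $0<x<1$, $|y|<\sigma x/\theta$, which has area $\sigma/\theta$. The part of the sector with $x<\delta$ contains on average $O(\delta^2)+o(1)$ points, uniformly in $p$. This proves Theorem \ref{thm:dir}.

For Corollary \ref{cor}(i), let $N$ be the number of directions seen from $p$. Then $N\sim\pi\theta T^2$, uniformly in $p$. A uniformly placed arc of length $2\pi\sigma/N$ contains no direction with probability $\int_\sigma^\infty F_{T,p}(s)\,ds$. By Theorem \ref{thm:dir} and monotonicity in $\sigma$, this integral converges in probability to $\mathrm e^{-\sigma}$. Since $F_{T,p}$ is decreasing, difference quotients give $F_{T,p}(s)\to\mathrm e^{-s}$ in probability for each $s>0$. Monotonicity makes the convergence uniform in $s$.

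For Corollary \ref{cor}(ii), take $T=\rho^{-1}$. Up to an event of vanishing probability, $\rho\ell_\rho>\xi$ means that $\Pi_T(\cP;Tq,e)$ has no point in $[0,\xi]\times[-1,1]$. Theorem \ref{thm:main}(i) gives the limit $\mathrm e^{-2\theta\xi}$.\qed

\end{document}
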